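\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}

\begin{document}

\title{On Wiegold's Conjecture for BFC Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{BFC group, derived subgroup, conjugacy class size, fixed point space}
\subjclass[2020]{20E45, 20F24, 20D60}

\begin{abstract}
Let $G$ be a group in which no element has more than $n$ conjugates. It is shown that $|G'| \leq n^{(1+\log_{2}n)/2}$. This bound was conjectured by Wiegold in 1957 and is attained whenever $n$ is a power of $2$. For a finite group it suffices to bound the class sizes of the elements outside one proper subgroup, or of the elements in one generating coset of a normal subgroup with cyclic quotient.
\end{abstract}
\maketitle

\section{Introduction}

A group is called a BFC group if its conjugacy classes are finite and of bounded size. In 1954 B.~H.~Neumann \cite{N} proved that such a group $G$ has finite derived subgroup $G'$. Three years later Wiegold \cite{W} gave an explicit bound for $|G'|$ in terms of an upper bound $n$ for the class sizes. Wiegold's conjecture, in the form stated in \cite{GM1}, is that
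$$|G'| \leq n^{(1+\log_{2}n)/2}.$$

Wiegold's estimate was improved by Macdonald \cite{Mac}, and Vaughan-Lee \cite{VL} proved the conjecture for nilpotent groups. P.~M.~Neumann and Vaughan-Lee \cite{NVL} obtained the exponent $(5+\log_{2}n)/2$ for solvable groups and $(3+5\log_{2}n)/2$ for all groups. With the Classification of Finite Simple Groups the latter exponent was lowered to $(41+\log_{2}n)/2$ by Cartwright \cite{C}, to $(13+\log_{2}n)/2$ by Segal and Shalev \cite{SS}, and to $(7+\log_{2}n)/2$ by Guralnick and Mar\'oti \cite{GM1}. To our knowledge this is the best general bound so far, and the conjecture has been open even for solvable groups. Related questions for groups with trivial center are considered by Gorshkov \cite{Go}.

Our main result confirms the conjecture.

\begin{thm}
\label{main}
Let $G$ be a group in which every element has at most $n$ conjugates. Then $|G'| \leq n^{(1+\log_{2}n)/2}$.
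\end{thm}

Theorem \ref{main} is deduced from a stronger statement which is better suited to induction. By a \emph{generating coset} of $G$ we mean a coset $aN$ of a normal subgroup $N$ such that $G = N\langle a \rangle$. The group $G$ itself is an example.

\begin{thm}
\label{coset}
Let $G$ be a finite group and let $p$ be a prime such that $|G|$ has no prime divisor less than $p$. If every element of some generating coset of $G$ has at most $n$ conjugates in $G$, then $|G'| \leq n^{(1+\log_{p}n)/2}$.
\end{thm}

The bound is attained for every $n = p^{b}$. (Take the largest group $G$ with $b+1$ generators and exponent dividing $p^{2}$ in which $G'$ is central and of exponent $p$. Then $|G:Z(G)| = p^{b+1}$, so class sizes are at most $p^{b}$, while $|G'| = p^{b(b+1)/2}$.) It is also attained by a non-trivial coset of $Q_{8}$ in $SL(2,3)$, with $p=2$ and $n=4$.

Wiegold also asked whether a finite $p$-group with a large derived subgroup is generated by elements with large conjugacy classes. This was answered affirmatively by Skutin \cite{Sk}. The next theorem extends Skutin's result to all finite groups.

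\begin{thm}
\label{generation}
Let $G$ and $p$ be as in Theorem \ref{coset}, and let $n \geq 1$ be a real number. If $|G'| > n^{(1+\log_{p}n)/2}$, then $G$ is generated by the elements which have more than $n$ conjugates.
\end{thm}

When all class sizes are at most $n$, the extremal groups are essentially $p$-groups.

\begin{thm}
\label{equality}
Let $G$ and $p$ be as in Theorem \ref{coset}. Suppose that every element of $G$ has at most $n$ conjugates and that $|G'| = n^{(1+\log_{p}n)/2}$. Then $n$ is a power of $p$, and $G$ is the direct product of a $p$-group and an abelian group.
\end{thm}

Our treatment of a normal subgroup has some parallels with the work of Guralnick and Mar\'oti \cite{GM2} on the non-coprime $k(GV)$-problem. They control the conjugacy classes of an extension by estimating the fixed point spaces of single elements, counting separately the elements for which the estimate is too weak, and applying the Orbit-Counting Lemma. We estimate fixed point spaces on the module $C/C'$, where $C$ is a normal subgroup of $G$. Lemma \ref{descent} loosely resembles their comparison of the fixed point spaces of an element and of a conjugate \cite[Section 4]{GM2}. Lemma \ref{abelian} is an eigenvalue count for the configuration of \cite[Section 2]{GM2}, a cyclic group acting irreducibly on the central quotient of a group of class $2$, with the exterior square in place of the enveloping algebra.

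Fixed point spaces were already applied to BFC groups in \cite{NVL}, \cite{SS} and \cite{GM1}. Our handling of normal subgroups of prime index, including the exceptional role of index $2$, adapts the arguments of Vaughan-Lee \cite{VL} and Skutin \cite{Sk} for $p$-groups. The new point is that a hypothesis on a single coset also passes to certain non-normal subgroups, so the induction can continue through non-central chief factors. The Classification is used only for non-abelian chief factors.

One may ask for more: if $n$ is exactly the largest class size, can $\log_{2}n$ in Theorem \ref{main} be replaced by the number of prime factors of $n$, counted with multiplicity? We do not decide this here.

\section{Bounding commutators by fixed point spaces}

The following conventions are in force until the end of Section 6. All groups are finite, $p$ is a fixed prime, and no group under consideration has order divisible by a prime less than $p$. Logarithms are to the base $p$. The \emph{breadth} of an element $x$ of $G$ is $b_{G}(x) = \log |x^{G}|$. Note that $b_{H}(x) \leq b_{G}(x)$ for $x \in H \leq G$.

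Put $f(t) = t(t+1)/2$, so that $n^{(1+\log n)/2} = p^{f(\log n)}$. The function $f$ is strictly increasing for $t \geq 0$, and
\begin{equation}
\label{f}
f(u+v) = f(u) + uv + f(v), \qquad f(t) = f(t-1) + t.
\end{equation}

Throughout this section $C$ is a normal subgroup of $G$, and $V = C/C'$ is viewed as a module for $G/C$.

\begin{lem}
\label{module}
Let $x, x_{1}, \ldots , x_{d}$ be elements of $G$.
\begin{enumerate}
\item $|[V,x]| = |V:C_{V}(x)| \leq |x^{C}|$.
\item If $G = \langle C, x_{1}, \ldots , x_{d} \rangle$, then $[C,G]/C' = [V,x_{1}] \cdots [V,x_{d}]$.
\item If $H = C \langle x \rangle$, then $H' = [C,H]$ and $H'/C' = [V,x]$.
\end{enumerate}
\end{lem}

\begin{proof}
The map $v \mapsto [v,x]$ is an endomorphism of $V$. Its kernel $C_{V}(x)$ contains the image of $C_{C}(x)$, which gives (1).

Let $U = [V,x_{1}] \cdots [V,x_{d}]$. Every $x_{i}$ normalizes $U$ and acts trivially on $V/U$, hence so does $G$. Thus $[V,G] \leq U$, and the reverse inclusion is clear. This is (2).

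The group $H/[C,H]$ is cyclic modulo a central subgroup, so it is abelian. Now (3) follows from (2) applied to $H$.
\end{proof}

Suppose that $C$ has prime index in $G$. We write $D(G,C)$ for the preimage in $C$ of the fixed point space $C_{V}(G)$. The next lemma says that, in passing from $G$ to $C$, breadths drop outside this subgroup. For $p$-groups compare \cite{VL} and \cite{Sk}.

\begin{lem}
\label{prime}
Let $|G:C| = r$ be a prime and put $D = D(G,C)$.
\begin{enumerate}
\item $|G':C'| = |C:D| \leq |g^{G}|$ for every $g \in G \setminus C$.
\item $b_{C}(x) = b_{G}(x) - \log r \leq b_{G}(x) - 1$ for every $x \in C \setminus D$.
\end{enumerate}
\end{lem}

\begin{proof}
If $g \in G \setminus C$, then $G = C\langle g \rangle$ and $C_{V}(g) = D/C'$. So (1) follows from Lemma \ref{module}. It also follows that no element of $G \setminus C$ centralizes an element $x$ of $C \setminus D$. Hence $C_{G}(x) \leq C$ and $|x^{G}| = r|x^{C}|$. Since $r \geq p$, we have (2).
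\end{proof}

In the second situation that we need, the breadth drops on a whole coset, with no exceptions.

\begin{lem}
\label{descent}
Let $a \in G$ and $H = C\langle a \rangle$. Let $w$ be the breadth of $aC$ in $G/C$, and suppose that $G/C$ is generated by $d$ conjugates of $aC$. If $b_{G}(x) \leq b$ for all $x \in aC$, then $b_{H}(x) \leq b-w$ for all $x \in aC$, and
$$\log |[C,G]| \leq \log |H'| + (d-1)(b-w).$$
\end{lem}

\begin{proof}
Let $x \in aC$. Then $H = C\langle x \rangle$, so $x^{H} = x^{C}$. The image of $C_{G}(x)$ in $G/C$ centralizes $aC$, and therefore
$$|x^{G}| = |G:C_{G}(x)C| \cdot |C:C_{C}(x)| \geq p^{w}|x^{H}|.$$
This proves the first assertion.

After conjugating the given generators we have $G = \langle C, a_{1}, \ldots , a_{d} \rangle$, where $a_{1} = a$ and every $a_{i}$ is conjugate to $a$. The fixed point spaces $C_{V}(a_{i})$ all have the same order. Hence $|[V,a_{i}]| \leq |a^{C}| \leq p^{b-w}$ for all $i$, by part (1) of Lemma \ref{module}. Parts (2) and (3) of that lemma show that $[C,G]/C'$ is the product of $H'/C'$ and the $d-1$ subgroups $[V,a_{i}]$ with $i \geq 2$. The inequality follows.
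\end{proof}

\section{Counting elements in a coset}

To apply Lemma \ref{prime} we must find elements of a generating coset which avoid certain subgroups. To apply Lemma \ref{descent} we must find an element of large breadth in a given coset. Both are obtained by counting.

\begin{lem}
\label{avoid}
Let $\Gamma$ be a generating coset of $G$ and let $K \leq G$. Then $|\Gamma \cap K| \leq |\Gamma|/|G:K|$. In particular, $\Gamma$ lies in no proper subgroup of $G$. If $\Gamma \cap K$ is not empty, then it is a generating coset of $K$.
\end{lem}

\begin{proof}
Let $\Gamma$ be a coset of the normal subgroup $N$. We may assume that there is an element $a \in \Gamma \cap K$. Then $G = N\langle a \rangle = NK$ and $\Gamma \cap K = a(N \cap K)$. Thus $|N:N \cap K| = |G:K|$, and $K = (N \cap K)\langle a \rangle$ by the modular law.
\end{proof}

Let $k(S)$ be the number of conjugacy classes of a group $S$. The following is the Orbit-Counting Lemma for a coset.

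\begin{lem}
\label{orbit}
Let $S$ be a normal subgroup of a group $X$. Every coset $\Gamma$ of $S$ in $X$ contains an element $y$ with $|C_{S}(y)| \leq k(S)$.
\end{lem}

\begin{proof}
An element $s$ of $S$ commutes with either none or exactly $|C_{S}(s)|$ of the elements of $\Gamma$. Hence
$$\sum_{y \in \Gamma} |C_{S}(y)| \leq \sum_{s \in S} |C_{S}(s)| = |S| k(S) = |\Gamma| k(S). \qedhere$$
\end{proof}

We use two facts about non-abelian simple groups. Both depend on the Classification.

\begin{thm}[Fulman, Guralnick, {\cite[Theorem 9.1]{FG}}]
\label{FG}
If $T$ is a non-abelian finite simple group, then $k(T) \leq |T|^{0.41}$.
\end{thm}

The second fact concerns the Schur multiplier $M(T)$. It can be read off from the list of multipliers in \cite{ATLAS}.

\begin{lem}
\label{mult}
If $T$ is a non-abelian finite simple group, then $|M(T)| \leq |T|^{1/2}$. Moreover $|M(A_{5})| = 2$.
\end{lem}

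\section{Groups whose derived subgroup is minimal normal}

Throughout this section $X$ is a group such that $S = X'$ is a minimal normal subgroup and $X/S$ is cyclic. Let $\Gamma$ be a coset of $S$ which generates $X/S$. Choose $y \in \Gamma$ with $|C_{S}(y)|$ as small as possible. Since $X = S\langle y \rangle$, the breadth of $y$ in $X$ is
$$w = \log |S:C_{S}(y)|.$$

Let $L$ be a group with a central subgroup $A$ such that $L/A = X$. Put $R = L'$ and $Z = R \cap A$, so that $R/Z \cong S$. We wish to bound $|R|$, and the number of conjugates of $y$ needed to generate $X$, in terms of $w$.

First we show that
\begin{equation}
\label{Z}
Z \leq R'.
\end{equation}
Let $\hat{y}$ be a preimage of $y$ in $L$. Then $L = RA\langle \hat{y} \rangle$ and $(RA)' = R'$. By part (3) of Lemma \ref{module} we have $R/R' = [RA/R', \hat{y}] = [R/R', \hat{y}]$. So the endomorphism $v \mapsto [v,\hat{y}]$ of the finite abelian group $R/R'$ is surjective, and hence injective. Since $\hat{y}$ centralizes $Z$, we obtain (\ref{Z}).

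\begin{lem}
\label{abelian}
Suppose that $S$ is abelian. Then $w \geq 1$, the group $X$ is generated by two conjugates of $y$, and $\log |R| \leq f(w)$. Equality in the last bound implies that $w$ is $1$ or $2$.
\end{lem}

\begin{proof}
Let $|S| = q^{e}$ with $q$ prime. The element $y$ acts irreducibly on $S$. It acts non-trivially, since $X$ is not abelian. Hence $C_{S}(y) = 1$ and $w = \log |S| \geq e$. It follows that $y^{X} = \Gamma$ and that $\langle y \rangle$ is a maximal subgroup complementing $S$. Thus $y$ and any other element of $\Gamma$ generate $X$.

By (\ref{Z}) we have $Z = R'$. As $Z$ is central in $L$, commutation in $R$ induces a surjective homomorphism $\Lambda^{2}S \to Z$ which is invariant under $y$. So $Z$ is a quotient of $\Lambda^{2}S$ on which $y$ acts trivially.

The characteristic polynomial of $y$ on $S$ is irreducible over the field of $q$ elements. Therefore it has $e$ distinct roots $\lambda_{1}, \ldots , \lambda_{e}$. The eigenvalues of $y$ on $\Lambda^{2}S$ are the products $\lambda_{i}\lambda_{j}$ with $i<j$. For each $i$ there is at most one $j$ with $\lambda_{i}\lambda_{j} = 1$. Hence the eigenvalue $1$ has multiplicity at most $e/2$, and $|Z| \leq q^{\lfloor e/2 \rfloor}$.

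If $e=1$, then $\log |R| = w \leq f(w)$, with equality only for $w=1$. If $e \geq 2$, then $w \geq 2$ and $\log |R| \leq 3w/2 \leq f(w)$, with equality only for $w=2$.
\end{proof}

For the next two lemmas suppose that $S$ is not abelian. Then $S$ is a direct power of a non-abelian simple group, and $p=2$ by the Odd Order Theorem. Put $s = \log |S|$. Theorem \ref{FG} gives $k(S) \leq |S|^{0.41}$. Hence, by Lemma \ref{orbit},
\begin{equation}
\label{w}
w \geq 0.59 s.
\end{equation}

\begin{lem}
\label{order}
If $S$ is not abelian, then $\log |R| < f(w)$.
\end{lem}

\begin{proof}
We have $R = R'Z$, so $R$ is perfect by (\ref{Z}). Thus $Z$ is a quotient of the Schur multiplier of $S$, which is the direct product of the multipliers of the simple factors. Lemma \ref{mult} gives $\log |R| \leq 1.5 s$.

If $S \not\cong A_{5}$, then $|S| \geq 168$ and $s>7$. By (\ref{w}),
$$f(w) \geq 0.295 s (0.59 s + 1) > 0.295 \cdot 5.13 \, s > 1.5 s.$$
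If $S \cong A_{5}$, then $|R| \leq 120$. Also $w \geq \log 12 > 3.5$ by Lemma \ref{orbit}, so $f(w) > 7 > \log 120$.
\end{proof}

\begin{lem}
\label{conjugates}
If $S$ is not abelian, then $X$ is generated by at most $w+1$ conjugates of $y$.
\end{lem}

\begin{proof}
Since $w>0$, the normal closure of $y$ contains the non-trivial subgroup $[S,y]$ of $S$. So it contains $S$ and is equal to $X$.

Define a chain $\langle y \rangle = H_{1} < H_{2} < \cdots < H_{d} = X$ as follows. If $H_{i} \neq X$, put $H_{i+1} = \langle H_{i}, y' \rangle$, where the conjugate $y'$ of $y$ is chosen to make $m_{i} = |H_{i+1}:H_{i}|$ as large as possible. A proper subgroup containing $y$ is not normal in $X$, so some conjugate of $y$ fails to normalize it. Hence $m_{i} \geq 3$ for all $i$. As $H_{i}S = X$, we also have $m_{i} = |H_{i+1} \cap S : H_{i} \cap S|$.

Suppose that $m_{i} = 3$, and put $H = H_{i}$. Let $y'$ be any conjugate of $y$. Then $H$ has index at most $3$ in $\langle H,y' \rangle$, so its core $H_{0}$ in this group has index at most $2$ in $H$. Therefore $y'$ normalizes $O^{2}(H) = O^{2}(H_{0})$. It follows that $O^{2}(H)$ is normal in $X$. It does not contain $S$, because $HS = X \neq H$. Thus $O^{2}(H) \cap S = 1$, and $H_{i} \cap S$ is a $2$-group. On the other hand, $3$ divides $|H_{j} \cap S|$ for every $j>i$. We conclude that at most one of the $m_{i}$ is equal to $3$.

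The product of the $m_{i}$ is $|X:\langle y \rangle| \leq |S|$. Hence $3 \cdot 4^{d-2} \leq |S|$. Since $s>5$, we get from (\ref{w}) that
$$d-1 < 0.5 s + 0.21 < 0.59 s \leq w. \qedhere$$
\end{proof}

We collect the results of this section in the form in which they will be used.

\begin{thm}
\label{chief}
Let $X$, $y$ and $w$ be as in the first paragraph of this section. Let $C$ be a normal subgroup of a group $G$ with $G/C = X$. Write $y = aC$ and $H = C\langle a \rangle$. Suppose that $b_{G}(x) \leq b$ for all $x \in aC$. Then $H$ is a proper subgroup of $G$, the elements of its generating coset $aC$ have breadth at most $b-w$ in $H$, and
$$\log |G'| \leq f(b) - f(b-w) + \log |H'|.$$
Equality implies that $w$ is an integer.
\end{thm}

\begin{proof}
The subgroup $H$ is proper since $X$ is not cyclic. By Lemmas \ref{abelian} and \ref{conjugates}, we may apply Lemma \ref{descent} with $d-1 \leq w$. This gives the assertion on breadths, and in particular $b-w \geq 0$. It also gives
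$$\log |[C,G]| \leq w(b-w) + \log |H'|.$$
The group $L = G/[C,G]$ is a central extension of $X$. By Lemmas \ref{abelian} and \ref{order} we have $\log |L'| \leq f(w)$, with equality only if $w$ is an integer. Finally, $|G'| = |L'| \cdot |[C,G]|$, and $f(w) + w(b-w) = f(b) - f(b-w)$ by (\ref{f}).
\end{proof}

\section{The proof of Theorem \ref{coset}}

Theorem \ref{coset} is part (1) of the following statement, with $D=G$ and $b = \log n$. The other two parts keep track of the subgroup produced by Lemma \ref{prime}.

\begin{thm}
\label{induction}
Let $\Gamma$ be a generating coset of $G$, let $G' \leq D \leq G$, and let $b$ be a real number. Suppose that $b_{G}(x) \leq b$ for all $x \in \Gamma$, and that $b_{G}(x) \leq b-1$ for all $x \in \Gamma \setminus D$.
\begin{enumerate}
\item We have $\log |G'| \leq f(b)$.
\item If $|G:D| \geq 3$, then $\log |G'| \leq f(b-1)$.
\item If $|G:D| = 2$, then $\log |G'| \leq f(b) - 1$.
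\end{enumerate}
In each of these bounds, equality implies that $b$ is an integer.
\end{thm}

We argue by induction on $|G|$. So assume from now on that Theorem \ref{induction} holds for all groups of order less than $|G|$. We begin with a consequence of this assumption.

\begin{lem}
\label{step}
Let $C$ be a normal subgroup of prime index in $G$, and let $\Gamma_{0}$ be a generating coset of $C$. Suppose that $b_{G}(x) \leq c$ for all $x \in \Gamma_{0}$, and that $\log |G':C'| \leq c$. Then $\log |G'| \leq f(c)$, with equality only if $c$ is an integer.
\end{lem}

\begin{proof}
Put $D_{0} = D(G,C)$. By Lemma \ref{prime} we have $|G':C'| = |C:D_{0}|$, and the hypotheses of Theorem \ref{induction} hold for $C$, $\Gamma_{0}$, $D_{0}$ and $c$.

If $D_{0} = C$, then $G' = C'$ and part (1) applies. If $|C:D_{0}| \geq 3$, then part (2) gives $\log |G'| \leq f(c-1) + c = f(c)$. If $|C:D_{0}| = 2$, then $p=2$ and part (3) gives $\log |G'| \leq (f(c)-1) + 1$. In each case, equality for $G$ forces equality in the bound used for $C$, so that $c$ is an integer.
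\end{proof}

We now prove part (1) for $G$. Write $\Gamma = aN$, where $N$ is normal in $G$. Then $G' \leq N$ and $b \geq 0$. If $G'=1$, then the bound is clear, and equality means that $b=0$. So let $G' \neq 1$.

First suppose that some normal subgroup $C$ of prime index in $G$ does not contain $N$. Then $CN=G$, so $\Gamma \cap C$ is not empty. By Lemma \ref{avoid}, this intersection is a generating coset of $C$, and there is an element $g \in \Gamma \setminus C$. Lemma \ref{prime} gives $\log |G':C'| \leq b_{G}(g) \leq b$. Now Lemma \ref{step}, with $c=b$, gives (1) together with the statement on equality.

Next suppose that every normal subgroup of prime index in $G$ contains $N$. No such subgroup contains $a$, and so $G = G'\langle a \rangle$. Choose a normal subgroup $C$ of $G$ such that $G'/C$ is a chief factor of $G$. The group $X = G/C$, with the image of the coset $aG'$, satisfies the assumptions of Section 4. The element $y$ chosen there is a coset of $C$ contained in $aG'$, and hence in $\Gamma$. So Theorem \ref{chief} applies.

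Let $H$ and $w$ be as in that theorem. By induction, $\log |H'| \leq f(b-w)$. Hence $\log |G'| \leq f(b)$. If equality holds, then both $w$ and $b-w$ are integers. This proves part (1) for $G$, for every choice of $\Gamma$ and $b$.

We turn to parts (2) and (3), so let $D \neq G$. Choose a subgroup $E$ of prime index $r$ in $G$ with $D \leq E$. By Lemma \ref{avoid} we may choose the representative $a$ of $\Gamma$ outside $E$. In particular $b \geq 1$. Put
$$N_{0} = N \cap E, \qquad C = N_{0}\langle a \rangle, \qquad \Gamma_{0} = aN_{0}.$$
Then $\Gamma_{0}$ is a generating coset of $C$, and it is contained in $\Gamma \setminus E$. Hence
\begin{equation}
\label{drop}
b_{G}(x) \leq b-1 \quad \text{for all } x \in \Gamma_{0}.
\end{equation}
The subgroup $C$ is normal in $G$, since $G' \leq N_{0}$. As $CN = G$, its index divides $|N:N_{0}|$. So this index is $1$ or $r$.

Suppose that $\log |G':C'| \leq b-1$. We claim that $\log |G'| \leq f(b-1)$, with equality only if $b$ is an integer. If $C=G$, this follows from (\ref{drop}) and part (1) applied to $\Gamma_{0}$. If $C \neq G$, it follows from (\ref{drop}) and Lemma \ref{step}. The claim gives (2) in this case. It also gives (3), because $f(b-1) = f(b) - b \leq f(b) - 1$, with equality only for $b=1$.

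It remains to consider the case $\log |G':C'| > b-1$. Then $C$ is a proper subgroup of index $r$. By Lemma \ref{prime}, every element of $G \setminus C$ has breadth greater than $b-1$. Hence $\Gamma \subseteq C \cup D$, and Lemma \ref{avoid} gives
$$1 \leq \frac{1}{r} + \frac{1}{|G:D|}.$$
Thus $r = |G:D| = 2$ and $p=2$, and only (3) has to be proved.

Put $D_{0} = D(G,C)$. By (\ref{drop}) and Lemma \ref{prime}, the hypotheses of Theorem \ref{induction} hold for $C$, $\Gamma_{0}$, $D_{0}$ and $b-1$. Since $\log |C:D_{0}| > b-1 \geq 0$, the subgroup $D_{0}$ is proper in $C$. So $\Gamma_{0} \setminus D_{0}$ is not empty. Its elements have breadth at most $b-2$ in $C$, whence $b \geq 2$. It follows that $|C:D_{0}| > 2$, and part (2) for $C$ gives $\log |C'| \leq f(b-2)$. Lemma \ref{prime}, applied with an element of $\Gamma \setminus C$, gives $\log |G':C'| \leq b$. Therefore
$$\log |G'| \leq f(b-2) + b = f(b) - (b-1) \leq f(b) - 1,$$
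and equality forces $b=2$.

The proofs of Theorems \ref{induction} and \ref{coset} are now complete.

\section{Generation and the extremal case}

We first prove Theorem \ref{generation}. Put $b = \log n$. The elements of breadth greater than $b$ generate a normal subgroup of $G$. Suppose that it is proper, and let $C$ be a maximal normal subgroup containing it. Every element of $G \setminus C$ then has breadth at most $b$. We must show that $\log |G'| \leq f(b)$.

If $G/C$ has prime order, then any non-trivial coset of $C$ is a generating coset, and Theorem \ref{coset} applies.

Otherwise $X = G/C$ is a non-abelian simple group. It satisfies the assumptions of Section 4 with $\Gamma = S = X$. The element $y$ is non-trivial by (\ref{w}), so it is a coset of $C$ consisting of elements of breadth at most $b$. Let $H$ and $w$ be as in Theorem \ref{chief}. Theorem \ref{coset} gives $\log |H'| \leq f(b-w)$, and hence $\log |G'| \leq f(b)$. Theorem \ref{generation} follows.

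We now prove Theorem \ref{equality} by induction on $|G|$. Apply Theorem \ref{induction} with $\Gamma = D = G$. It shows that $b = \log n$ is an integer. So $n$ and $|G'| = p^{f(b)}$ are powers of $p$. Consequently $G = PQ$, where $P$ is a normal Sylow $p$-subgroup and $Q$ is an abelian $p'$-group. We must show that $Q$ centralizes $P$, and we may assume that $Q \neq 1$.

Let $C$ be a subgroup of prime index $r$ in $G$ which contains $P$. Then $C$ is normal and $r>p$. Suppose that $C' \neq G'$. By Lemma \ref{prime}, the subgroup $D(G,C)$ is proper in $C$, and the elements of $C$ outside it have at most $n/r$ conjugates in $C$. In particular $n/r \geq 1$. Theorem \ref{generation} now gives
$$\log |C'| \leq f(b - \log r) < f(b-1).$$
Since $\log |G':C'| \leq b$, we get $\log |G'| < f(b)$, a contradiction.

Thus $C' = G'$, and $C$ satisfies the hypotheses of Theorem \ref{equality}. By induction $C$ is the direct product of $P$ and an abelian group, so $G' = P'$. Hence the $p'$-group $Q$ acts trivially on $P/P'$, and therefore on $P$. This establishes Theorem \ref{equality}.

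\section{Infinite groups}

In this section we deduce Theorem \ref{main}, using a standard reduction to finite groups. Let $G$ be any group in which every element has at most $n$ conjugates.

By B.~H.~Neumann's theorem \cite{N}, the group $G'$ is finite. It is therefore generated by finitely many commutators, and there is a finitely generated subgroup $H$ of $G$ with $H' = G'$. The center of $H$ is the intersection of the centralizers of finitely many generators, so it has finite index in $H$. Hence $Z(H)$ is finitely generated, and it contains a torsion-free subgroup $A$ of finite index.

We have $A \cap H' = 1$. So $H/A$ is a finite group whose derived subgroup is isomorphic to $G'$, and its conjugacy classes have size at most $n$. Apply Theorem \ref{coset} to $H/A$, with $p=2$ and with the whole group as the generating coset. This gives $|G'| \leq n^{(1+\log_{2}n)/2}$, which is Theorem \ref{main}.

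\begin{thebibliography}{99}

\bibitem{C} M. Cartwright, The order of the derived group of a BFC-group, \emph{J. London Math. Soc.} (2) \textbf{30} (1984), 227--243.

\bibitem{ATLAS} J. H. Conway, R. T. Curtis, S. P. Norton, R. A. Parker and R. A. Wilson, \emph{Atlas of Finite Groups}, Oxford University Press, 1985.

\bibitem{FG} J. Fulman and R. M. Guralnick, Bounds on the number and sizes of conjugacy classes in finite Chevalley groups with applications to derangements, \emph{Trans. Amer. Math. Soc.} \textbf{364} (2012), 3023--3070.

\bibitem{Go} I. Gorshkov, On the order of a finite group with trivial centre and bounded conjugacy classes, arXiv:2609.31387.

\bibitem{GM1} R. M. Guralnick and A. Mar\'oti, Average dimension of fixed point spaces with applications, \emph{Adv. Math.} \textbf{226} (2011), 298--308.

\bibitem{GM2} R. M. Guralnick and A. Mar\'oti, On the non-coprime $k(GV)$ problem, \emph{J. Algebra} \textbf{385} (2013), 80--101.

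\bibitem{Mac} I. D. Macdonald, Some explicit bounds in groups with finite derived groups, \emph{Proc. London Math. Soc.} (3) \textbf{11} (1961), 23--56.

\bibitem{N} B. H. Neumann, Groups covered by permutable subsets, \emph{J. London Math. Soc.} \textbf{29} (1954), 236--248.

\bibitem{NVL} P. M. Neumann and M. R. Vaughan-Lee, An essay on BFC groups, \emph{Proc. London Math. Soc.} (3) \textbf{35} (1977), 213--237.

\bibitem{SS} D. Segal and A. Shalev, On groups with bounded conjugacy classes, \emph{Quart. J. Math. Oxford} (2) \textbf{50} (1999), 505--516.

\bibitem{Sk} A. Skutin, Proof of a conjecture of Wiegold, \emph{J. Algebra} \textbf{526} (2019), 1--5.

\bibitem{VL} M. R. Vaughan-Lee, Breadth and commutator subgroups of $p$-groups, \emph{J. Algebra} \textbf{32} (1974), 278--285.

\bibitem{W} J. Wiegold, Groups with boundedly finite classes of conjugate elements, \emph{Proc. Roy. Soc. London Ser. A} \textbf{238} (1957), 389--401.

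\end{thebibliography}

\end{document}
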